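\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assump}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\sO{\mathcal{O}}
\def\fa{\mathfrak{a}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\fp{\mathfrak{p}}
\def\fP{\mathfrak{P}}
\def\fq{\mathfrak{q}}
\def\fr{\mathfrak{r}}
\def\fz{\mathfrak{z}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}

\title[]{Effective Nullstellensatz and ideal membership over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

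\begin{document}

\begin{abstract}
We study degree bounds for polynomial ideals over $\Z$.
Let $f_1,\dots,f_s\in\Z[x_1,\dots,x_n]$ have degree at most $d$, where $d\geq 3$, and let $L$ be the sum of the absolute values of their coefficients.
As an arithmetic counterpart of a theorem of Koll\'ar, we show that if the $f_j$ generate the unit ideal, then $1=\sum g_jf_j$ with $g_j\in\Z[x_1,\dots,x_n]$ and $\deg g_jf_j\leq d^n((n+1)\log_2L+4)$.
The order of growth in $d$ and $L$ is optimal.
We also prove that ideal membership over $\Z$ can be certified in degree $(3d)^{2^{n+1}}(1+\log_2L)$.
This lowers the exponent $2^{O(n\log n)}$ in a theorem of Aschenbrenner to the order of Hermann's bound over a field.
\end{abstract}

\maketitle

\section{Introduction}
The \emph{effective Nullstellensatz} asks how large the degrees in an identity $1=\sum g_jf_j$ have to be, when $f_1,\dots,f_s$ are polynomials of degree at most $d$ in $n$ variables which generate the unit ideal.
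Over a field, the answer is known.
After the work of Brownawell \cite{Bro87} in characteristic zero, Koll\'ar \cite{Kol88} obtained the sharp bound $d^n$ for $n\geq 2$ and $d\geq 3$ in every characteristic (see also \cite{EL99}, \cite{Jel05}).
For the more general \emph{ideal membership problem}, Hermann's method gives a bound $d^{O(2^n)}$ (\cite{Her26}, \cite{Sei74}), and doubly exponential growth cannot be avoided (\cite{MM82}).

Over $\Z$, there are two different questions.
In the first, one allows a denominator and looks for an identity $a=\sum b_jf_j$ with a non-zero integer $a$.
Nearly optimal bounds are known for this question (see \cite{BY91}, \cite{Phi91}, \cite{KPS01}, \cite{DKS13}).
In the second, which is often called Kronecker's problem (see \cite{GM94}), no denominator is allowed.
The degrees then depend on the logarithmic height $h$ of the $f_j$.
Aschenbrenner \cite{Asc04} proved the bound
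\begin{equation}\label{eq:asc}
(2d)^{2^{O(n\log(n+1))}}(h+1)
\end{equation}
for ideal membership, and a singly exponential bound for the unit ideal.
For the unit ideal, one removes each prime factor of $a$ by using the Nullstellensatz modulo that prime.
Each removal costs $d^n$ in the degree, and $\log|a|$ can be of order $d^nh$.
Hence, even with the best bounds for $a$, this method gives degrees of order $d^{2n}h$.
The subject of this paper is the true order of growth in the second question.

The first main result determines it for the Nullstellensatz.
We write $\|f\|$ for the sum of the absolute values of the coefficients of $f$.

\begin{thm}\label{thm:A}\textup{(Theorem \ref{thm:A'})}
Let $d\geq 3$, and let $f_1,\dots,f_s\in\Z[x_1,\dots,x_n]$ be non-zero polynomials of degree at most $d$.
Put $\fa:=(f_1,\dots,f_s)$, $L:=\sum_j\|f_j\|$, and
\[
e:=\lfloor d^n((n+1)\log_2L+4)\rfloor .
\]
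Then $(\sqrt{\fa})^e\subset\fa$.
If $\fa$ is the unit ideal, then $1=\sum_jg_jf_j$ for some $g_j\in\Z[x_1,\dots,x_n]$ with $\deg g_jf_j\leq e$.
\end{thm}

\noindent
As $L\to\infty$, there are examples in which the first assertion needs the exponent $(1-o(1))d^n\log_2L$, and examples in which the second needs the degree $(1-o(1))(d^n-d^{n-1})\log_2L$ (Proposition \ref{prop:lower}).
The true order is therefore $d^nh$.
We also obtain the following consequences.
\begin{description}
\item[B\'ezout identities of small height]\mbox{}\\
At the cost of adding $4nd^n+d$ to the degree, the $g_j$ can be chosen with heights essentially as small as those known for identities with a denominator (Corollary \ref{cor:height}).
\item[Membership in complete intersections]\mbox{}\\
If $f_1,\dots,f_r$ is a regular sequence with $r\leq n$, then every $f\in(f_1,\dots,f_r)$ has a representation of degree at most $\deg f+d^r+rd^{r-1}\log_2L$ (Corollary \ref{cor:ci}).
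For the case of a field, see \cite{DFGS91}.
\end{description}

\noindent
The second main result improves \eqref{eq:asc}.

\begin{thm}\label{thm:B}\textup{(Theorem \ref{thm:B'})}
Let $d\geq 1$, and let $f,f_1,\dots,f_s\in\Z[x_1,\dots,x_n]$ be non-zero polynomials of degree at most $d$ with $f\in(f_1,\dots,f_s)$.
Then $f=\sum_jg_jf_j$ for some $g_j\in\Z[x_1,\dots,x_n]$ with
\[
\deg g_j\leq(3d)^{2^{n+1}}\bigl(1+\log_2\max_j\|f_j\|\bigr).
\]
\end{thm}

\noindent
The proof follows the strategy of \cite{Asc04}, which is to run Hermann's method over $\Q$ and over rings of restricted power series, and to combine the results.
The improvement comes from working over an infinite residue field, so that every change of coordinates is linear, and from carrying the inhomogeneous equation through both inductions.
A variant bounds syzygies over any Pr\"ufer domain (Theorem \ref{thm:prufer}).

Theorem \ref{thm:A} is deduced from the following statement about homogeneous ideals.
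The height $h(F_1,\dots,F_s)$ is defined in Section \ref{sec:prelim}, and it equals $\log\sum_j\|F_j\|$ if $K=\Q$.

\begin{thm}\label{thm:C}\textup{(Theorem \ref{thm:C'}, cf.\,\cite{Kol88})}
Let $K$ be a number field and $\fp$ a maximal ideal of $\sO_K$.
Let $I\subset\sO_K[x_0,\dots,x_n]$ be generated by non-zero forms $F_1,\dots,F_s$ of degree $d\geq 3$.
Then $(\sqrt I)^e\subset I\sO_{K,\fp}[x_0,\dots,x_n]$ for
\[
e=4d^n+\left\lfloor\frac{(n+1)d^n\,h(F_1,\dots,F_s)}{\log N\fp}\right\rfloor .
\]
\end{thm}

\noindent
We use Koll\'ar's induction on the annihilators of local cohomology.
Philippon \cite{Phi91} adapted Koll\'ar's method to arithmetic rings in order to bound the denominator $a$.
Here we annihilate the components lying in a closed fiber by powers of $\sqrt I$, and not by a constant.
The required exponents are bounded by the multiplicities of these components, and a single arithmetic B\'ezout inequality controls all the multiplicities together.
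This is why the factor $d^n$ appears only once.

\begin{rmk}
The upper and lower bounds for Theorem \ref{thm:A} differ by a factor of about $n+1$, and we do not determine the best constant.
As in \cite{Kol88}, quadrics are covered only by taking $d=3$.
\end{rmk}

\section{Preliminaries}\label{sec:prelim}
\subsection{Notations}
We fix the following conventions.
\begin{itemize}
\item Unless otherwise stated, $n\geq 1$. The zero polynomial has degree $-\infty$. The degree of a vector of polynomials is the maximum of the degrees of its entries.
\item For a number field $K$, the letter $\sigma$ runs over all embeddings $K\to\C$. For non-zero polynomials $F_1,\dots,F_s$ over $\sO_K$, we put
\[
h(F_1,\dots,F_s):=\sum_\sigma\log\sum_j\|\sigma F_j\|.
\]
This number is non-negative, since the norm of a non-zero algebraic integer has absolute value at least one. We write $N\fp:=\#(\sO_K/\fp)$.
\item Let $O$ be a Dedekind domain, and let $Z$ be a cycle of pure codimension on $\P^n_O$. We denote by $\deg Z$ the degree of its generic fiber, which is zero if that fiber is empty. For a maximal ideal $\fp$, we denote by $v_\fp(Z)$ the degree over $O/\fp$ of the part of $Z$ whose components lie in the fiber over $\fp$.
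\item If a form $G$ vanishes on no component of $Z$, then $Z\cdot G$ denotes the intersection of $Z$ with the divisor of $G$.
\end{itemize}

\subsection{Base change}
Our assertions say that an element lies in a given submodule, so they can be checked one prime at a time.

\begin{lem}\label{lem:local}
Let $R$ be a ring, $N\subset M$ be $R$-modules, and $z\in M$.
Suppose that for each maximal ideal $\fp$ there is a faithfully flat $R_\fp$-algebra $O$ with $z\otimes1\in N\otimes_RO$.
Then $z\in N$.
\end{lem}

\begin{proof}
The submodule of $M/N$ generated by $z$ vanishes after tensoring with each such $O$. Hence it vanishes at every maximal ideal.
\end{proof}

\subsection{Graded rings of dimension one}

\begin{lem}\label{lem:dimone}
Let $A$ be an Artinian local ring, and let $M$ be a one-dimensional graded quotient of $A[x_0,\dots,x_n]$ without embedded primes.
Let $\mu$ be the length of $M_t$ for $t\gg0$.
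If a form $G$ of degree $d\geq 1$ is a non-zero divisor on $M$, then $(M/GM)_t=0$ for $t\geq\mu+d-1$.
\end{lem}

\begin{proof}
After replacing $A$ with $A[T]_{\fm_AA[T]}$, we may assume that the residue field is infinite.
Then some linear form $\ell$ is a non-zero divisor on $M$, and the length of $M_t$ is the sum of the lengths of $(M/\ell M)_k$ for $k\leq t$.
In particular, $M/\ell M$ has length $\mu$.
If one of its graded pieces vanishes, then so do all later ones.
Thus $(M/\ell M)_k=0$ for $k\geq\mu$, and $M_t$ has length $\mu$ for $t\geq\mu-1$.
The injection $G\colon M_{t-d}\to M_t$ is therefore bijective for $t\geq\mu+d-1$.
\end{proof}

\subsection{Heights of cycles}
Let $K$ be a number field.
For a positive integer $t$, we give $\sO(1)$ on $\P^n(\C)$ the smooth metric for which a form $G$ of degree $d$ has pointwise norm
\[
|G|_t(x):=|G(x)|\Bigl(\sum_j|x_j|^{2t}\Bigr)^{-d/2t}.
\]
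Note that $|G|_t\leq\|G\|$.
Let $\omega_t$ be the first Chern form of this metric.
If $\psi$ is the map which raises each coordinate to the $t$-th power, then $t\omega_t=\psi^*\omega_1$. Hence $\omega_t$ is semipositive.

Let $h_t$ be the associated height of cycles on $\P^n_{\sO_K}$ (\cite[Sections 3.1 and 3.2]{BGS94}).
It is additive, and $h_t(Z)=v_\fp(Z)\log N\fp$ if $Z$ lies in the fiber over $\fp$.
If $Z$ has dimension $k+1\geq1$ and a form $G$ of degree $d$ over $\sO_K$ vanishes on no component of $Z$, then
\begin{equation}\label{eq:bgs}
h_t(Z\cdot G)=d\,h_t(Z)+\sum_\sigma\int_{Z_\sigma(\C)}\log|\sigma G|_t\ \omega_t^k .
\end{equation}

\begin{lem}\label{lem:height}
Let $Z$ be an effective cycle of pure dimension.
\begin{enumerate}
\item We have $h_t(Z)\geq0$.
\item In the situation of \eqref{eq:bgs}, we have $h_t(Z\cdot G)\leq d\,h_t(Z)+h(G)\deg Z$.
\item We have $h_t(\P^n_{\sO_K})=h_1(\P^n_{\sO_K})/t$.
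\end{enumerate}
\end{lem}

\begin{proof}
For (1), we may assume that $Z$ is integral, and we use induction on its dimension.
The zero-dimensional case is clear.
Otherwise we apply \eqref{eq:bgs} to a coordinate $x_j$ which does not vanish on $Z$.
Since $|x_j|_t\leq1$, we get $h_t(Z)\geq h_t(Z\cdot x_j)\geq0$.

Assertion (2) follows from \eqref{eq:bgs}, because $\omega_t^k$ defines a positive measure of mass $\deg Z$ on $Z_\sigma(\C)$.

For (3), we apply \eqref{eq:bgs} along the coordinate flag and obtain
\[
h_t(\P^n_{\sO_K})=-[K:\Q]\sum_{k=0}^n\int_{\P^k(\C)}\log|x_k|_t\ \omega_t^k .
\]
The integrand equals $t^{-k-1}\psi^*(\log|x_k|_1\,\omega_1^k)$, and $\psi$ has degree $t^k$ on $\P^k$.
\end{proof}

\section{Saturation and vertical multiplicities}
This section contains the proof of Theorem \ref{thm:C}.
We first bound the exponent of a saturation in terms of the multiplicities of certain cycles.
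We then estimate the multiplicities of the vertical components by heights.
Both steps take place in the following setting.

\begin{assump}\label{assump}
$O$ is a Dedekind domain which is not a field, $S=O[x_0,\dots,x_n]$, and $\fn=(x_0,\dots,x_n)$.
We are given a non-zero homogeneous ideal $\fr\subset\fn$ and non-zero forms $G_1,\dots,G_r$ of degree $d\geq3$, where $1\leq r\leq n+2$.
For each $i$, the subset $V(G_1,\dots,G_i)\setminus V(\fr)$ of $\Spec S$ is empty or of pure codimension $i$.
\end{assump}

Put $\rho:=\min(r,n+1)$.
We define effective cycles of codimension $i$ on $\P^n_O$ by $Y_0:=[\P^n_O]$ and
\[
Y_{i-1}\cdot G_i=Y_i+Z_i\qquad(1\leq i\leq\rho),
\]
where $Z_i$ collects the components contained in $V(\fr)$.
These intersections are proper by Assumption \ref{assump}, and the construction commutes with localization of $O$.
B\'ezout's theorem on the generic fiber gives
\begin{equation}\label{eq:bezout}
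\deg Y_k+\sum_{i=1}^kd^{k-i}\deg Z_i=d^k\qquad(0\leq k\leq\min(r,n)).
\end{equation}
For a maximal ideal $\fp$ of $O$, we put
\[
w_\fp:=v_\fp(Y_\rho)+\sum_{i=1}^\rho d^{\rho-i}v_\fp(Z_i).
\]

\subsection{Annihilators of local cohomology}

\begin{prop}\label{prop:saturation}\textup{(cf.\,\cite{Kol88})}
Under Assumption \ref{assump}, suppose that $O$ is a discrete valuation ring with maximal ideal $\fp$.
Put $e:=d^r+w_\fp$ if $r\leq n$, and $e:=4d^n+w_\fp$ otherwise.
Then
\[
\fr^e\cdot\bigl((G_1,\dots,G_r):\fr^\infty\bigr)\subset(G_1,\dots,G_r).
\]
If $r=n+2$, then $\fr^e\subset(G_1,\dots,G_r)$.
\end{prop}

\begin{proof}
The ring $S$ is regular of dimension $n+2$.
The only primes containing $\fn$ are $\fn$, of codimension $n+1$, and $\fm:=\fp S+\fn$.
Moreover, $\fm$ is the only homogeneous prime of codimension $n+2$.
We put $J_0:=0$ and
\[
J_i:=(G_1,\dots,G_i):\fr^\infty,\qquad I_i:=J_{i-1}+(G_i),\qquad N_i:=J_i/I_i .
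\]
The associated primes of $S/J_i$ are those of $S/(G_1,\dots,G_i)$ which do not contain $\fr$.
By Assumption \ref{assump} and the unmixedness theorem, they have codimension $i$, and for $i<r$ none of them contains $G_{i+1}$.
In particular, $J_{n+2}=S$ if $r=n+2$, so the last assertion follows from the first.
We have exact sequences
\begin{gather}
0\to S/J_{i-1}\xrightarrow{\ G_i\ }S/J_{i-1}\to S/I_i\to0,\label{eq:seq1}\\
0\to N_i\to S/I_i\to S/J_i\to0.\label{eq:seq2}
\end{gather}
Note that $J_i=I_i:\fr^\infty$.
By induction and \cite[Lemma A.2.7]{Ful98}, the cycles of $\Proj(S/I_i)$ and $\Proj(S/J_i)$ are $Y_i+Z_i$ and $Y_i$ for $i\leq\rho$.

Let $\ell_i\geq 0$ be the least integer such that $\fr^{\ell_i}(N_i)_\fq=0$ for all primes $\fq$ of codimension $i$.
Define $a_0:=0$ and $a_i:=3a_{i-1}+\ell_i$.
We prove the following by induction on $i$.
\begin{itemize}
\item[$(\mathrm{A}_i)$] $\fr^{\ell_i+a_{i-1}}N_i=0$.
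\item[$(\mathrm{B}_i)$] $\fr^{a_i}H^j_\fz(S/J_i)=0$ for every proper ideal $\fz$ and every $j<\codim\fz-i$.
\end{itemize}
The statement $(\mathrm B_0)$ holds because $S$ is Cohen--Macaulay.
Assume $(\mathrm B_{i-1})$.
If $T:=\fr^{\ell_i}N_i$ is non-zero, then its annihilator $\fz$ has codimension at least $i+1$.
Hence $H^0_\fz(S/J_{i-1})=0$, and \eqref{eq:seq1} gives
\[
T\subset H^0_\fz(S/I_i)\subset H^1_\fz(S/J_{i-1}).
\]
Since $1<\codim\fz-(i-1)$, the last module is annihilated by $\fr^{a_{i-1}}$. This proves $(\mathrm A_i)$.

Now let $\fz$ be any proper ideal, and let $j<\codim\fz-i$.
By \eqref{eq:seq1} and $(\mathrm B_{i-1})$ in degrees $j$ and $j+1$, the ideal $\fr^{2a_{i-1}}$ annihilates $H^j_\fz(S/I_i)$.
By $(\mathrm A_i)$, the ideal $\fr^{\ell_i+a_{i-1}}$ annihilates $H^{j+1}_\fz(N_i)$.
Thus $(\mathrm B_i)$ follows from \eqref{eq:seq2}.

The statement $(\mathrm A_i)$ says that $\fr^{\ell_i+a_{i-1}}J_i\subset J_{i-1}+(G_i)$.
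For $i=n+2$ the exponent $\ell_{n+2}$ suffices, because $S$ has no prime of larger codimension.
Consequently $\fr^EJ_r\subset(G_1,\dots,G_r)$, where
\begin{equation}\label{eq:E}
E:=\sum_{i=1}^\rho(\ell_i+a_{i-1})+\ell_{n+2}=\sum_{i=1}^\rho\frac{3^{\rho-i}+1}{2}\,\ell_i+\ell_{n+2}.
\end{equation}
Here we put $\ell_{n+2}:=0$ if $r\leq n+1$.

It remains to estimate $\ell_i$.
A prime $\fq$ of codimension $i$ with $(N_i)_\fq\neq0$ contains $\fr$ and is a minimal prime of $I_i$. In particular, it is homogeneous.
There are three cases.
\begin{itemize}
\item Suppose that $\fq\not\supset\fn$. Then the length of $(S/I_i)_\fq$ is a coefficient of $Z_i$. Hence $(N_i)_\fq$ is annihilated by $\fr^{\deg Z_i+v_\fp(Z_i)}$.
\item Suppose that $\fq=\fn$, so $i=n+1$. We apply Lemma \ref{lem:dimone} to $(S/J_n)\otimes_O\operatorname{Frac}O$. Since $\fr\subset\fn$, the module $(N_i)_\fq$ is annihilated by $\fr^{\deg Y_n+d-1}$.
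\item Suppose that $\fq=\fm$, so $i=n+2$. The associated primes of $S/J_{n+1}$ are closed points of $\P^n_O$, so $J_{n+1}$ contains a power of $\fp$. By Lemma \ref{lem:dimone} for $S/J_{n+1}$, the module $N_i$ is annihilated by $\fr^{v_\fp(Y_{n+1})+d-1}$.
\end{itemize}
Since $d\geq3$, we have $(3^k+1)/2\leq d^k$ and $(3^{k+1}+1)/2\leq2d^k$ for $k\geq0$.
If $r\leq n$, then \eqref{eq:E} and \eqref{eq:bezout} give
\[
E\leq\sum_{i=1}^rd^{r-i}(\deg Z_i+v_\fp(Z_i))\leq d^r+w_\fp .
\]
If $r\geq n+1$, then $\deg Z_{n+1}=0$, and we get
\[
E\leq2\sum_{i=1}^nd^{n-i}\deg Z_i+\deg Y_n+2(d-1)+w_\fp\leq4d^n+w_\fp .\qedhere
\]
\end{proof}

\subsection{An arithmetic B\'ezout inequality}

\begin{prop}\label{prop:vertical}
Under Assumption \ref{assump}, suppose that $O$ is the semi-localization of $\sO_K$ at a finite set $\Sigma$ of maximal ideals, where $K$ is a number field.
Suppose also that every $G_i$ has coefficients in $\sO_K$ and satisfies $h(G_i)\leq H$.
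Then
\[
\sum_{\fp\in\Sigma}w_\fp\log N\fp\leq\rho\,d^{\rho-1}H .
\]
\end{prop}

\begin{proof}
Let $\overline Y_i$ and $\overline Z_i$ be the closures of our cycles in $\P^n_{\sO_K}$.
The cycle $\overline Y_{i-1}\cdot G_i-\overline Y_i-\overline Z_i$ is effective, since it is the part of $\overline Y_{i-1}\cdot G_i$ lying in closed fibers outside $\Sigma$.
We have $\deg Y_{i-1}\leq d^{i-1}$ by \eqref{eq:bezout}.
Thus Lemma \ref{lem:height} (1) and (2) give
\[
h_t(\overline Y_i)+h_t(\overline Z_i)\leq d\,h_t(\overline Y_{i-1})+d^{i-1}H .
\]
Multiplying by $d^{\rho-i}$ and summing over $i$, we obtain
\[
h_t(\overline Y_\rho)+\sum_{i=1}^\rho d^{\rho-i}h_t(\overline Z_i)\leq d^\rho h_t(\P^n_{\sO_K})+\rho\,d^{\rho-1}H .
\]
The vertical components contribute $\sum_{\fp\in\Sigma}w_\fp\log N\fp$ to the left-hand side, and the other components contribute a non-negative amount.
We conclude by letting $t\to\infty$ and using Lemma \ref{lem:height} (3).
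\end{proof}

\subsection{The homogeneous Nullstellensatz}
To reach Assumption \ref{assump}, we need general linear combinations of the generators.
As in \cite{KPS01}, we take roots of unity as coefficients, so that the height does not grow.

\begin{lem}\label{lem:roots}
Let $K$, $\fp$ and $I=(F_1,\dots,F_s)$ be as in Theorem \ref{thm:C}.
There are a finite extension $K'/K$ unramified at $\fp$ and roots of unity $\zeta_1,\dots,\zeta_{n+2}\in K'$ with the following property.
Assumption \ref{assump} holds for the semi-localization $O$ of $\sO_{K'}$ at the primes above $\fp$, the ideal $\fr:=\sqrt I\,S$, and the forms
\[
G_i:=\sum_{j=1}^s\zeta_i^{\,j}F_j\qquad(1\leq i\leq n+2).
\]
\end{lem}

\begin{proof}
The ideal $\sqrt I$ is non-zero and homogeneous, and it is contained in the prime ideal $(x_0,\dots,x_n)$.
Let $p$ be the residue characteristic of $\fp$.
Suppose that $\zeta_1,\dots,\zeta_{i-1}$ have been chosen.
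Let $K_{i-1}$ be the field they generate over $K$, and let $O_{i-1}$ be the integral closure of $\sO_{K,\fp}$ in $K_{i-1}$.

Let $\Xi$ be the finite set consisting of the generic point of $\Spec O_{i-1}[x_0,\dots,x_n]$ and the generic points of $V(G_1,\dots,G_{i-1})\setminus V(I)$.
For $\xi\in\Xi$, the polynomial $\sum_jF_j(\xi)T^j\in\kappa(\xi)[T]$ is non-zero, and $\kappa(\xi)$ has characteristic $0$ or $p$.
Choose a prime number $\ell\neq p$ so large that none of these polynomials vanishes at a primitive $\ell$-th root of unity.
Let $\zeta_i$ be a primitive $\ell$-th root of unity.

Then $O_i$ is finite \'etale over $O_{i-1}$.
Hence the earlier codimension conditions are preserved, and the corresponding generic points over $O_i$ lie above points of $\Xi$.
The element $\zeta_i$ has order $\ell$ in each of their residue fields, so $G_i$ vanishes at none of them.
Thus $G_i\neq0$, and the $i$-th codimension condition follows from Krull's principal ideal theorem.
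\end{proof}

\begin{thm}\label{thm:C'}\textup{(Theorem \ref{thm:C})}
Let $K$ be a number field and $\fp$ a maximal ideal of $\sO_K$.
Let $I\subset\sO_K[x_0,\dots,x_n]$ be generated by non-zero forms $F_1,\dots,F_s$ of degree $d\geq3$, and put $h:=h(F_1,\dots,F_s)$.
Then $(\sqrt I)^e\subset I\sO_{K,\fp}[x_0,\dots,x_n]$ for $e=4d^n+\lfloor(n+1)d^nh/\log N\fp\rfloor$.
\end{thm}

\begin{proof}
Take $K'$ and $G_1,\dots,G_{n+2}$ as in Lemma \ref{lem:roots}.
The height of $G_i$, computed over $K'$, is at most $[K':K]h$.
By Proposition \ref{prop:vertical},
\[
\sum_{\fP\mid\fp}w_\fP\log N\fP\leq(n+1)d^n[K':K]h .
\]
Since $\fp$ is unramified in $K'$, we have $\sum_{\fP\mid\fp}\log N\fP=[K':K]\log N\fp$.
Hence some $\fP$ above $\fp$ satisfies $w_\fP\leq(n+1)d^nh/\log N\fp$.
Proposition \ref{prop:saturation} over $\sO_{K',\fP}$ now gives
\[
(\sqrt I)^e\subset(G_1,\dots,G_{n+2})\subset I\sO_{K',\fP}[x_0,\dots,x_n].
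\]
The theorem follows because $\sO_{K',\fP}$ is faithfully flat over $\sO_{K,\fp}$.
\end{proof}

\section{Proof of Theorem \ref{thm:A} and its applications}
Throughout this section, $d\geq3$, and $f_1,\dots,f_s\in\Z[x_1,\dots,x_n]$ are non-zero polynomials of degree at most $d$.
We put
\[
\fa:=(f_1,\dots,f_s),\qquad L:=\sum_j\|f_j\|,\qquad e:=\lfloor d^n((n+1)\log_2L+4)\rfloor .
\]
We also put $F_j:=x_0^df_j(x_1/x_0,\dots,x_n/x_0)$ and $I:=(F_1,\dots,F_s)\subset\Z[x_0,\dots,x_n]$.

\begin{thm}\label{thm:A'}\textup{(Theorem \ref{thm:A})}
We have $(\sqrt\fa)^e\subset\fa$.
For every non-zero $f\in\sqrt\fa$, there are $g_j\in\Z[x_1,\dots,x_n]$ with
\[
f^e=\sum_jg_jf_j,\qquad\deg g_jf_j\leq e(1+\deg f).
\]
\end{thm}

\begin{proof}
We have $h(F_1,\dots,F_s)=\log L$, and $\log p\geq\log2$ for every prime number $p$.
Hence $(\sqrt I)^e\subset I$ by Theorem \ref{thm:C'} and Lemma \ref{lem:local}.

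Let $F$ be the homogenization of a non-zero $f\in\sqrt\fa$.
Homogenizing a relation $f^k\in\fa$, we find that $x_0^NF^k\in I$ for some $N$.
Thus $x_0F\in\sqrt I$.
Any product of $e$ elements of this form lies in $I$, and setting $x_0=1$ gives the first assertion.
Moreover, $(x_0F)^e=\sum_jH_jF_j$ with forms $H_j$ of degree $e(1+\deg f)-d$.
Setting $x_0=1$ gives the second assertion.
\end{proof}

The following variants of the standard Masser--Philippon example (see \cite{Bro87}) show that the order of $e$ in $d$ and $L$ cannot be lowered.

\begin{prop}\label{prop:lower}
Let $n\geq2$ and $a\geq1$.
Put $f_0:=2^a$, $f_1:=x_1^d-2$, and $f_i:=x_i^d-x_{i-1}$ for $2\leq i\leq n-1$.
\begin{enumerate}
\item If $f_n:=x_n^d-x_{n-1}$, then $x_n^k\in(f_0,\dots,f_n)$ if and only if $k\geq ad^n$.
\item If $f_n:=1-x_{n-1}x_n^{d-1}$, then $f_0,\dots,f_n$ generate the unit ideal, and every identity $1=\sum_jg_jf_j$ over $\Z$ satisfies $\deg g_nf_n>a(d^n-d^{n-1})$.
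\end{enumerate}
In both cases, $\sum_j\|f_j\|=2^a+2n+1$.
\end{prop}

\begin{proof}
For $N\geq1$, the ring $\Z_2[y]/(y^N-2)$ is a discrete valuation ring with uniformizer $y$.
Hence, in $R_N:=\Z[y]/(y^N-2,2^a)$, we have $y^k=0$ if and only if $k\geq aN$.
In (1), the quotient ring is $R_{d^n}$ with $y=x_n$.

In (2), the quotient by $f_0,\dots,f_{n-1}$ is $R_N[x_n]$ with $N=d^{n-1}$ and $y=x_{n-1}$.
In this ring $f_n$ is a unit, and its inverse is $\sum_{k<aN}y^kx_n^{k(d-1)}$.
The polynomial $g_n$ maps to this inverse, so $\deg g_nf_n\geq(d-1)(aN-1)+d$.
\end{proof}

Next, we control the coefficients.
We use the following form of \cite[Theorem 1]{KPS01}.
If the $f_j$ have no common zero in $\C^n$, then $a=\sum_jb_jf_j$ for a positive integer $a$ and polynomials $b_j$ over $\Z$ of degree at most $4nd^n$, such that $a$ and all coefficients of the $b_j$ have absolute value at most $\exp(h_0)$, where
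\[
h_0:=4n(n+1)d^n\bigl(\log L+\log s+(n+7)d\log(n+1)\bigr).
\]

\begin{cor}\label{cor:height}
If $\fa$ is the unit ideal, then $1=\sum_jg_jf_j$ over $\Z$, where $\deg g_jf_j\leq e+4nd^n+d$ and all coefficients of the $g_j$ have absolute value at most $2L(4nd^n+1)^n\exp(h_0)$.
\end{cor}

\begin{proof}
Take the polynomials given by Theorem \ref{thm:A'} for $f=1$.
Replace each of their coefficients with its remainder modulo $a$, and call the resulting polynomials $g_j'$.
Then $q:=(1-\sum_jg_j'f_j)/a$ has integer coefficients of absolute value at most $L$, and $\deg q\leq e$.
The polynomials $g_j:=g'_j+qb_j$ have the required properties, since $b_j$ has at most $(4nd^n+1)^n$ terms.
\end{proof}

\begin{cor}\label{cor:ci}
Suppose that $s=r\leq n$ and that $f_1,\dots,f_r$ is a regular sequence in $\Z[x_1,\dots,x_n]$.
Then every non-zero $f\in\fa$ can be written as $\sum_jg_jf_j$ over $\Z$ with
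\[
\deg g_jf_j\leq\deg f+d^r+rd^{r-1}\log_2L .
\]
\end{cor}

\begin{proof}
For every prime number $p$, Assumption \ref{assump} holds with $O=\Z_{(p)}$, $\fr=(x_0)$ and $G_i=F_i$.
Proposition \ref{prop:vertical} gives $w_{(p)}\leq rd^{r-1}\log_2L$.
The homogenization $F$ of $f$ lies in $I:x_0^\infty$.
By Proposition \ref{prop:saturation} and Lemma \ref{lem:local}, we get $x_0^kF\in I$ for $k=d^r+\lfloor rd^{r-1}\log_2L\rfloor$.
Now set $x_0=1$.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}
We prove the theorem for systems of linear equations.
An \emph{$(m,d)$-system} is an equation $Ay=b$ with at most $m$ rows, in which the entries of $A$ and $b$ are polynomials of degree at most $d$.
Here $m,d\geq1$.
The inductions in this section start from $n=0$.
We put
\[
m_0:=m,\qquad m_{k+1}:=3m_k^2d,\qquad D(n,m):=\sum_{k=0}^{n-1}m_kd .
\]
Then $3m_kd=(3md)^{2^k}$, and for $n\geq1$ we have
\begin{equation}\label{eq:D}
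D(n,m)=md+D(n-1,m_1),\qquad D(n,m)\leq(3md)^{2^{n-1}} .
\end{equation}

\subsection{Hermann's reduction}\label{subsec:hermann}
We recall the two operations of Hermann's method (\cite{Her26}, \cite{Sei74}), with the normalization of minors used in \cite{Asc04}.

First, suppose that an $(m,d)$-system is solvable in a domain $T$ containing the polynomial ring, and that $A$ has rank $r\geq1$.
Select $r$ linearly independent rows of $A$.
The other equations follow from the selected ones, since $(A\,|\,b)$ also has rank $r$.
Let $\gamma$ be a non-zero constant dividing all $r\times r$ minors of the selected rows of $A$.
Let $\gamma\Delta$ be a non-zero such minor, say on the first $r$ columns.
By Cramer's rule, the system is equivalent over $T$ to
\begin{equation}\label{eq:cramer}
\Delta y_i+\sum_{j>r}\alpha_{ij}y_j=\beta_i\qquad(1\leq i\leq r),
\end{equation}
where $\gamma\alpha_{ij}$ and $\gamma\beta_i$ are minors of $(A\,|\,b)$ up to sign.
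We have $\beta_i\in T$ because there is a solution, and $\Delta$, $\alpha_{ij}$, $\beta_i$ are polynomials of degree at most $md$.
With $\mathbf e_j$ denoting the standard basis vectors, the vectors
\begin{equation}\label{eq:kernel}
\Delta\mathbf e_j-\sum_{i\leq r}\alpha_{ij}\mathbf e_i\qquad(j>r)
\end{equation}
lie in the kernel of $A$.
By adding multiples of them to a solution, we can change each $y_j$ with $j>r$ by any multiple of $\Delta$.

Second, suppose that we look for solutions which are polynomials in $x_n$ of degree at most $md$.
We take their coefficients as new unknowns and compare the powers of $x_n$ in $Ay=b$.
This gives at most $m((m+1)d+1)\leq m_1$ equations, which form an $(m_1,d)$-system in the remaining variables.
We call it the \emph{expanded system}.

\subsection{Solutions with a denominator}

\begin{lem}\label{lem:rational}
Let $Ay=b$ be an $(m,d)$-system over $\Z[x_1,\dots,x_n]$ which is solvable over $\Q[x_1,\dots,x_n]$.
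Let $\Lambda\geq1$ satisfy $\sum_i\|A_{ij}\|\leq\Lambda$ for all $j$.
Then there are a positive integer $\delta$ and a vector $y$ over $\Z[x_1,\dots,x_n]$ such that
\[
Ay=\delta b,\qquad\deg y\leq D(n,m),\qquad\delta\leq\Bigl(\Lambda\prod_{k=0}^{n-1}(3m_kd)^d\Bigr)^{m_n}.
\]
\end{lem}

\begin{proof}
We may assume that $A\neq0$, and we use \eqref{eq:cramer} with $\gamma=1$.
If $n=0$, we can take $\delta=|\Delta|$, which is at most $\Lambda^m$ by Hadamard's inequality.

Let $n\geq1$ and $t:=\deg\Delta$.
There are integers $0\leq c_i\leq md$ such that the leading form of $\Delta$ does not vanish at $(c_1,\dots,c_{n-1},1)$.
The substitution $x_i\mapsto x_i+c_ix_n$ for $i<n$ is an automorphism over $\Z$ which preserves degrees.
It multiplies each $\|A_{ij}\|$ by at most $(1+md)^d\leq(3md)^d$.

After this substitution, the coefficient of $x_n^t$ in $\Delta$ is a non-zero constant.
By division with remainder, there is a solution over $\Q[x_1,\dots,x_n]$ with $\deg_{x_n}y_j<t$ for $j>r$.
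Then \eqref{eq:cramer} shows that $\deg_{x_n}y_i\leq md$ for $i\leq r$.
Hence the expanded system is solvable over $\Q[x_1,\dots,x_{n-1}]$.
In each of its columns, the sum of the norms of the entries is at most $\Lambda(3md)^d$.
The lemma follows from the induction hypothesis and \eqref{eq:D}.
\end{proof}

\subsection{Solutions at a prime}
Let $O$ be a complete discrete valuation ring with uniformizer $\varpi$ and infinite residue field.
Let $T_n$ be the $\varpi$-adic completion of $O[x_1,\dots,x_n]$.

We use the Weierstrass theorems (\cite[Sections 5.2.1 and 5.2.2]{BGR84}).
If $\Delta\in T_n$ is monic of degree $t$ in $x_n$ modulo $\varpi$, then $\Delta=uW$, where $u\in T_n^\times$ and $W\in T_{n-1}[x_n]$ is monic of degree $t$.
Moreover,
\[
T_n=WT_n\oplus\bigoplus_{k<t}T_{n-1}x_n^k .
\]
Reducing $\Delta=uW$ modulo $\varpi$ shows that $u\equiv1\pmod\varpi$.
Comparing the direct sum with polynomial division by $W$, we also obtain
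\begin{equation}\label{eq:weier}
z\in T_n\ \text{ and }\ Wz\in T_{n-1}[x_n]\quad\Longrightarrow\quad z\in T_{n-1}[x_n].
\end{equation}

\begin{lem}\label{lem:padic}
Let $Ay=b$ be an $(m,d)$-system over $O[x_1,\dots,x_n]$ which is solvable over $T_n$.
Then there are a vector $y$ and a polynomial $c$, both over $O[x_1,\dots,x_n]$ and of degree at most $D(n,m)$, such that
\[
Ay=cb,\qquad c\equiv1\pmod\varpi .
\]
\end{lem}

\begin{proof}
The cases $n=0$ and $A=0$ are clear.
Otherwise, we choose the minor and the constant $\gamma\in O$ in Section \ref{subsec:hermann} so that $\Delta\not\equiv0\pmod\varpi$.
The residue field is infinite.
Hence, after a linear change of coordinates over $O$ and after multiplying $\gamma$ by a unit, we may assume that $\Delta$ is monic in $x_n$ modulo $\varpi$, say of degree $t$.

Write $\Delta=uW$ as above.
By \eqref{eq:weier}, the unit $u$ is a polynomial in $x_n$ of degree at most $md-t$.
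By Weierstrass division, there is a solution $y$ over $T_n$ such that $y_j\in T_{n-1}[x_n]$ has degree less than $t$ for $j>r$.
For $i\leq r$, equation \eqref{eq:cramer} reads
\[
W\cdot uy_i=\beta_i-\sum_{j>r}\alpha_{ij}y_j .
\]
By \eqref{eq:weier} again, $uy_i$ is a polynomial in $x_n$ of degree at most $md$.

Put $y':=uy$ and write $u=1+\varpi w$.
Then $(y',w)$ is a solution of the $(m,d)$-system
\[
Ay'-\varpi wb=b ,
\]
and its entries lie in $T_{n-1}[x_n]$ and have degree at most $md$ in $x_n$.
Thus the corresponding expanded system is solvable over $T_{n-1}$.
By the induction hypothesis and \eqref{eq:D}, we obtain a polynomial vector $y''$ and polynomials $w''$, $c'$, all of degree at most $D(n,m)$, with
\[
Ay''-\varpi w''b=c'b,\qquad c'\equiv1\pmod\varpi .
\]
The pair $y''$ and $c:=c'+\varpi w''$ has the required properties.
\end{proof}

\subsection{Solutions over the integers}

\begin{thm}\label{thm:B'}\textup{(Theorem \ref{thm:B}, cf.\,\cite{Asc04})}
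Let $n\geq1$, and let $Ay=b$ be an $(m,d)$-system over $\Z[x_1,\dots,x_n]$ which is solvable in this ring.
Let $\Lambda\geq1$ satisfy $\sum_i\|A_{ij}\|\leq\Lambda$ for all $j$.
Then there is a solution of degree at most $(3md)^{2^{n+1}}(1+\log_2\Lambda)$.
\end{thm}

\begin{proof}
Put $B:=(3md)^{2^{n-1}}$.
Then $D(n,m)\leq B$, $m_n=B^2/(3d)$, and $\prod_{k<n}3m_kd\leq B^2$.
By Lemma \ref{lem:rational}, we have $Ay'=\delta b$ with $\deg y'\leq B$ and
\[
\log_2\delta\leq\frac{B^2}{3d}(\log_2\Lambda+2d\log_2B)\leq B^2(\log_2\Lambda+\log_2B).
\]

Let $p$ be a prime number, and let $O$ be the ring of Witt vectors of $\overline{\mathbb F}_p$.
By Lemma \ref{lem:padic}, we have $Ay''=(1-pw)b$ over $O[x_1,\dots,x_n]$, where $y''$ and $w$ have degree at most $B$.
Put $a:=\ord_p\delta$.
The vector
\[
y:=\Bigl(\sum_{k=0}^{a-1}(pw)^k\Bigr)y''+\frac{p^a}{\delta}\,w^ay'
\]
has entries in $O[x_1,\dots,x_n]$ and satisfies $Ay=b$.
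Since $a\leq\log_2\delta$ and $1+\log_2B\leq B$, we have
\[
\deg y\leq(a+1)B\leq B^3(\log_2\Lambda+\log_2B+1)\leq B^4(1+\log_2\Lambda).
\]
This bound does not depend on $p$.
We conclude by applying Lemma \ref{lem:local} to the $\Z$-module of all vectors $Ay$, where $y$ has integer coefficients and $\deg y\leq B^4(1+\log_2\Lambda)$.
\end{proof}

\begin{rmk}
The bound does not involve the coefficients of $b$.
Linear growth in $\log\Lambda$ is necessary by Proposition \ref{prop:lower}.
Doubly exponential growth in $n$ is also necessary.
Indeed, the examples of \cite{MM82} consist of differences of monomials, and for such polynomials membership over $\Q$ and over $\Z$ are equivalent.
\end{rmk}

\section{More general coefficient rings}
For homogeneous equations, no height is needed.
Aschenbrenner \cite{Asc04} bounded the degrees of generators of syzygy modules over Pr\"ufer domains, with an exponent of the same shape as in \eqref{eq:asc}.
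We finish by lowering this exponent as well.

\begin{thm}\label{thm:prufer}
Let $R$ be a Pr\"ufer domain, and let $A$ be a matrix over $R[x_1,\dots,x_n]$ with $m$ rows and entries of degree at most $d$, where $d\geq1$.
Then the kernel of $A$ is generated by vectors of degree at most $(3md)^{2^n}$.
\end{thm}

\begin{proof}
Both the kernel and its part of bounded degree commute with flat base change.
For a maximal ideal $\fp$, the ring $R[T]_{\fp R[T]}$ is a valuation ring with infinite residue field, and it is faithfully flat over $R_\fp$.
By Lemma \ref{lem:local}, we may therefore assume that $R$ is a valuation ring with infinite residue field.

Call a matrix \emph{graded} if there are integers $p_i$ and $q_j$ such that its $(i,j)$ entry is zero or homogeneous of degree $q_j-p_i$.
We claim that the kernel of a graded matrix in $N$ variables, with at most $m$ rows and entries of degree at most $d$, is generated in degree at most $D(N,m)$.

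This is clear if $N=0$ or if the matrix is zero.
Otherwise, choose $\gamma$ and the minor in Section \ref{subsec:hermann} so that $\Delta$ has a unit coefficient.
The polynomial $\Delta$ is homogeneous.
Hence, after a linear change of coordinates over $R$, it is a unit multiple of a monic polynomial in the last variable.
By division with remainder and \eqref{eq:cramer}, the kernel is generated by the vectors \eqref{eq:kernel} together with the solutions of degree at most $md$ in the last variable.
The latter form the kernel of the expanded system.
That system is again graded: we give the $k$-th coefficient of the $i$-th equation the weight $p_i+k$, and the $k$-th coefficient of the $j$-th unknown the weight $q_j+k$.
The claim follows by induction and \eqref{eq:D}.

Finally, homogenize all entries of $A$ to degree $d$ with a new variable $x_0$.
Every element of the kernel of $A$ is the dehomogenization of an element of the kernel of the resulting graded matrix.
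The theorem follows from the claim, since $D(n+1,m)\leq(3md)^{2^n}$.
\end{proof}

\end{document}
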